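# Entropy of algebraically stable birational maps of $\mathbb P^k$

Claude

*Autonomous unpublished manuscript*

*Abstract.* Let $f$ be a birational map of $\mathbb P^k$ whose two indeterminacy sets have dimensions $k-s-1$ and $s-1$. De Thélin and Vigny obtained a mixing hyperbolic measure of maximal entropy when the orbits of these sets approach each other slowly enough. We prove that such a measure exists as soon as the two orbits are disjoint. It is a geometric intersection of limits of iterated linear subspaces, and the main point is that this intersection is not zero. Monge–Ampère capacities take the place of super-potentials.

**MSC:** 37F80, 32H04, 32U20, 37A35.
**Keywords:** birational maps, capacities, woven currents, entropy, hyperbolic measure.

## 1. Introduction

The topological entropy of a rational map is at most the logarithm of its largest dynamical degree [DS1]. When that degree exceeds all the others, Guedj [Gu] proposed that the bound is attained by a mixing hyperbolic measure. Hénon maps are the model case [BLS]. Their theory extends to regular automorphisms [Si] and regular birational maps [DS2], for which the recurrent dynamics stays away from the indeterminacy points.

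For birational maps of surfaces, Bedford and Diller [BD] replaced this separation by a finite energy condition. Dujardin [Du] computed the entropy, and showed that it suffices for the two Green currents to have a nonzero geometric intersection. The energy condition holds over number fields [JR], but can fail over $\mathbb C$ [Fa, Bu].

In higher dimension, De Thélin and Vigny [DV] consider a birational map $f$ of $\mathbb P^k$. Let $d,\delta$ be the degrees of $f,f^{-1}$ and $I^+,I^-$ their indeterminacy sets. They assume that, for some $1\le s\le k-1$,
$$\dim I^+=k-s-1,\qquad \dim I^-=s-1,\tag{1}$$
and that $f$ is algebraically stable in the sense that
$$\bigcup_{n\ge0}f^{-n}(I^+)\cap\bigcup_{n\ge0}f^{n}(I^-)=\varnothing.\tag{2}$$
They also impose an energy condition, which is an integrated form of
$$\sum_n d^{-n}\log\operatorname{dist}(I^+,f^n(I^-))>-\infty,\qquad \sum_n \delta^{-n}\log\operatorname{dist}(I^-,f^{-n}(I^+))>-\infty .$$
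They then construct a mixing hyperbolic measure of maximal entropy. Vigny [Vi] treated generic rational maps by related methods. Recently Luo and Zhou [LZ] proved that, under (1) and (2), at most one measure of maximal entropy integrates the logarithm of the distance to the critical set. Their theorem does not address existence.

We remove the energy condition, for all $k$ and $s$. Let $\omega$ be the Fubini–Study form and put $\lambda=d^s$.

**Theorem 1.** *Let $f$ satisfy (1) and (2). There is an invariant probability measure $\mu$, with no mass on proper algebraic subsets, such that:*

1. *$\mu$ is mixing;*
2. *$h_\mu(f)=h_{\rm top}(f)=s\log d$;*
3. *$\mu$ is hyperbolic: almost everywhere there is an invariant splitting $E^u\oplus E^s$, of dimensions $s$ and $k-s$, with*
$$\limsup_{n\to\infty}\tfrac1n\log\|Df^{-n}|_{E^u}\|\le-\tfrac12\log d,\qquad \limsup_{n\to\infty}\tfrac1n\log\|Df^{n}|_{E^s}\|\le-\tfrac12\log\delta .$$

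*Moreover, $\mu$ is bounded by a multiple of a cluster value of*
$$i^{-2}\sum_{1\le n,n'\le i}\lambda^{-n-n'}(f^{n'})^*\omega^s\wedge(f^n)_*\omega^{k-s}.\tag{3}$$

Under the energy condition, (3) converges to the ergodic measure of [DV], which is therefore $\mu$. Example 2.1 shows that the theorem covers further maps in every dimension. We claim no integrability of $\log\|Df\|$, which explains the form of the third assertion. We do not prove that $\mu$ accounts for all the mass of (3), nor that it is the only measure of maximal entropy.

The first step is the following result. In bidegree $(1,1)$ it is due to Sibony [Si].

**Theorem 2.** *Under (1) and (2), no cluster value of $\lambda^{-n}(f^n)^*\omega^s$ or of $\lambda^{-n}(f^n)_*\omega^{k-s}$ charges a hypersurface.*

Section 2 proves Theorem 2. Section 3 shows that a definite proportion of the intersections between forward images of an $s$-plane and backward images of a $(k-s)$-plane remain isolated in the limit. Section 4 builds $\mu$ from these intersections, following Dujardin's idea. We also use Dinh's argument for woven currents [Di], and the volume methods of Gromov [Gr] and Yomdin [Yo]. For Sinai billiards, a comparable recurrence hypothesis was removed by Climenhaga and Day [CD].

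The capacities $\operatorname{Cap}_\alpha$ and their properties (C1)–(C4) are collected in the Appendix, which should be read first.

## 2. Mass of the iterates near the critical set

### 2.1. A family of birational maps

Assume (1) and (2), and write $g=f^{-1}$. By [DV, §3.1], $\lambda=\delta^{k-s}$, and $(f^n)^*\omega^q$ has mass $d^{qn}$ for $q\le s$ and $\delta^{(k-q)n}$ for $q\ge s$. This mass is at most $2^{-n}\lambda^n$ when $q\ne s$.

An *orbit* is a sequence whose consecutive pairs lie in the closure of the graph of $f$. Every $g^n$ is holomorphic near $I^+$. If an orbit meets $I^+$, its earlier points lie in $I^+_\infty=\bigcup_{n\ge0} g^n(I^+)$, a countable union of varieties of dimension at most $k-s-1$. Define $I^-_\infty$ symmetrically.

**Example 2.1.** The automorphism $f_0=(z_2+z_1^2,\dots,z_k+z_{k-1}^2,z_1)$ satisfies (1) with $s=k-1$. Here $I^+$ is the point $p$ at infinity of the $z_k$-axis $\Delta$. Consider the irreducible family of maps $f=Af_0$, with $A\in{\rm PGL}$ and $A(f_0(\Delta))=\Delta$. Each induces an automorphism $\phi$ of $\Delta$ with $\phi(p)\in I^-$.

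Compose a generic member with a strong homothety repelling from $p$ and attracting to a generic hyperplane. A neighbourhood of that hyperplane then traps the orbit of $I^-$, so (2) holds. Hence (2) holds outside countably many proper subvarieties of the family. So, for all but countably many angles, some member satisfies (2) and has $\phi$ conjugate to the rotation of that angle. For suitable Liouville angles, $\sum\delta^{-n}\log\operatorname{dist}(g^n(p),I^-)=-\infty$. As $I^+$ is a point, the energy condition of [DV] fails.

Choose homogeneous lifts $F,F'$ of $f,g$ such that
$$u=d^{-1}\log\|F\|-\log\|\cdot\|\le0,\qquad u'=\delta^{-1}\log\|F'\|-\log\|\cdot\|\le0 .$$
The functions $U_n=\sum_{l<n}d^{-l}u\circ f^l$ and $U'_n=\sum_{l<n}\delta^{-l}u'\circ g^l$ are $\omega$-psh. Write $F'\circ F=P\cdot{\rm id}$ and $F\circ F'=Q\cdot{\rm id}$. For consecutive points $x,y$ of an orbit,
$$\log\|Q(y)\|=d\,u(x)+d\delta\,u'(y),\qquad\log\|P(x)\|=d\delta\,u(x)+\delta\,u'(y).\tag{4}$$

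Fix a homogeneous polynomial $h$ divisible by $Q$, scaled so that $w=(\deg h)^{-1}\log\|h\|\le-1$. Constants $C$ depend only on $f$ and $h$, and may change from line to line. By (4), $|u(x)|+|u'(y)|\le C|w(y)|$. If $P$ divides $h$, the same holds with $|w(x)|$.

Since $F$ and $F'$ are Lipschitz on the unit sphere, induction gives the following distortion estimate.

**(D)** *If an orbit $z_0,\dots,z_N$ satisfies $N+\sum_{l<N}(|u(z_l)|+|u'(z_{l+1})|)\le D$, then $f,\dots,f^N$ are holomorphic and $e^{CD}$-bi-Lipschitz on the ball of radius $e^{-2CD}$ about $z_0$.*

Let $V$ be a random $s$-plane, and let $\mathbb E$ denote the mean over $V$. Almost surely $V$ avoids $I^+_\infty$, so $x_n=f^n|_V$ is holomorphic of algebraic degree $d^n$. Put
$$\alpha_n=x_n^*\omega,\qquad\nu_n=\lambda^{-n}\alpha_n^s,\qquad \operatorname{Cap}_n=\operatorname{Cap}_{\alpha_n},\qquad a_n=|w(x_n)|.$$
We call $a_n$ the *depth* at time $n$. For $n\le n'$, (C2) gives
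$$\operatorname{Cap}_{n'}(K1_E)\le\operatorname{Cap}_n\Big(\big(d^{n-n'}K+\sum_{n\le l<n'}d^{n-l}|u(x_l)|\big)1_E\Big).\tag{5}$$
Likewise $y_n=g^n|_{V'}$ for a random $(k-s)$-plane $V'$. We shift the origin of time freely.

### 2.2. Two upper bounds

The next lemma is used in two settings. In the first, $Y=V$ is mapped by $x_0$ to $X=\mathbb P^k$. In the second, $Y=V\times V'$ is mapped to $X=\mathbb P^k\times\mathbb P^k$, the dynamics is $f\times g$, and $\omega,w,u,u'$ are the sums of the corresponding objects for $f$ and $g$.

Put $p=\dim Y$, $q=\dim X-p$ and $\alpha=x_0^*\omega$. Let $\Gamma$ be a smooth model of the graph of orbits $(z_0,\dots,z_N)$, and let $\omega_l=z_l^*\omega$. For $J\subset\{1,\dots,N\}$ put
$$W=\sum_{l\in J}w(z_l),\qquad\omega_J=\sum_{l\in J}\omega_l .$$
We also evaluate $W$ along the orbits of points of $Y$. Let $\Omega$ be a smooth positive closed $(p,p)$-form on $X$, viewed on $\Gamma$ through $z_N$.

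**Lemma 2.2.** *Let $B\ge1$, $t\ge CN$ and $\log\|\Omega\|_{C^1}\le Bt$. Let $K=t$, or, in the first setting, $K=|W|$. Suppose that on $E\subset Y$ we have $|W|\ge t$ and $\sum_{l<N}(|u(x_l)|+|u'(x_{l+1})|)\le BK<\infty$. Then*
$$\frac{\int_Ex_N^*\Omega}{\int_Y\alpha^p}\le CB^C\operatorname{Cap}_\alpha(K1_E)\Big(1+\int_{W<-t/8}\omega_0^q\wedge\Omega+\int_\Gamma\omega_J\wedge(\omega_0+\omega_J)^{q-1}\wedge\Omega\Big).$$

*Proof.* We may assume that $E$ is compact and, after splitting it, that $x_0(E)$ lies in the closed unit polydisc of a standard chart. Let the integer $A$ be a large multiple of $B$.

If $K=t$, put $b=e^{-At}$. Otherwise put $b=\prod_{l\in J}(h(z_l)/\sigma(z_l)^{\deg h})^A$, where $\sigma$ is a unit linear form. Averaging over $\sigma$ and discarding at most half of the integral, we may assume $\sum_l|\log\|\sigma(x_l)\||\le CN$ on $E$. In both cases $|b|\le e^{-AK/2}$ on the orbits starting within $e^{-CBK}$ of $x_0(\xi)$, for $\xi\in E$.

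Let $\zeta$ be in the unit ball of $\mathbb C^{p+q}$. By (D) and Cauchy's estimates, the equation $z_0=x_0(\xi)+\zeta b(z)$ has a unique solution $z\in\Gamma$ near the orbit of $\xi$. As a function of $x_0$, it is $e^{-AK/4}$-close to that orbit in the $C^1$ sense. Hence $z_N^*\Omega\ge x_N^*\Omega-\alpha^p$ on $E$.

Let $\mathcal E\subset Y\times\Gamma$ be the set of all these pairs $(\xi,z)$, and let $\Xi=(z_0-x_0(\xi))/b(z)$, a rational map to $\mathbb P^{p+q}$. Integrating over $\zeta$ gives
$$\int_Ex_N^*\Omega\le\int_E\alpha^p+C\int_{\mathcal E}\Xi^*\omega^{p+q}\wedge\Omega .$$
The first term accounts for the $1$ in the statement. Put $\theta=\alpha+\omega_0+\omega_J$. Clearing denominators in $\Xi$ gives $\Xi^*\omega\le CA(\theta+dd^c\psi)$, where $\psi\le0$ is $\theta$-psh and $\psi>-K/4$ on $\mathcal E$.

Let $v$ be given by (C3) for $K1_E$. Put $H=\max(v,W)$ and $t'=t/4$. Almost everywhere on $\mathcal E$ we have $H\le1-K$, so
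$$\mathcal E\subset\{H+t'<\psi\}\subset\{H<-t'\}.$$
By the comparison principle it suffices to bound $\int_{H<-t'}(\theta+dd^cH)^{p+q}\wedge\Omega$. This integral is unchanged when $H$ is replaced by $H'=\max(H,-2t')$.

With $v'=\max(v,-t')$ and $W'=\max(W,-t')$,
$$\{H<-t'\}\subset\{v'+W'<H'/8-3t'/2\}\subset\{v<0\}\times\{W<-t/8\}.$$
A second comparison gives the bound
$$C\int_{v<0}(\alpha+dd^cv)^p\cdot\int_{W<-t/8}(\omega_0+\omega_J+dd^cW')^q\wedge\Omega .$$
Apply (C3) to the first factor and expand the second. $\square$

In the first setting $z_0=[F'^N(z_N)]$. So the proof also works with $\omega_0$ replaced by $\delta^Nz_N^*(\omega+dd^c\tilde U')$, where $\tilde U'\ge U'_N$ is continuous, $\omega$-psh, and equal to $U'_N$ at the endpoints of the perturbed orbits. Also, the class $\delta^{N-l}\omega_N-\omega_l$ is pseudo-effective. Hence, if $J\subset[m,N]$ and $\Omega$ has mass $1$, the last integral in the lemma is at most $C\delta^{-m}\lambda^N$.

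**Lemma 2.3.** *Let $0<\gamma\le1$ and $K=\sum_{m<l\le N}a_l$. Suppose that $CN\le t\le K<\infty$ and $\sum_{0<l\le m}a_l\le BK$ on $E$.*

*(i) With $\varepsilon_N(t)\to0$ as $t\to\infty$, uniformly in $V$ and in the origin of time,*
$$\operatorname{Cap}_N(\gamma K1_E)\le CB^C(\delta^{-m}+\gamma+\varepsilon_N(t))\operatorname{Cap}_0(K1_E).$$

*(ii) If also $\delta^N(1+\sum_{0<l\le N}|u'(x_l)|)\le\gamma K$ on $E$, then*
$$\operatorname{Cap}_N(\gamma^2\delta^{-N}K1_E)\le CB^C(\delta^{-m}+\gamma)\operatorname{Cap}_0(K1_E).$$

*Proof.* Take $E$ compact, and let $v$ be given by (C3) for $\alpha_0$ and $K1_E$. Put $\bar\alpha=\sum_{l=0}^N\alpha_l$, $H=\max(v,-K)$ and
$$\Psi=-\frac15\Big(K+t+\frac1B\sum_{0<l\le m}a_l+\frac{\delta^N}\gamma\big(1+\sum_{0<l\le N}|u'(x_l)|\big)\Big),$$
omitting the last term in case (i). Let $\gamma'=\gamma$ in case (i) and $\gamma'=\gamma^2\delta^{-N}$ in case (ii). Then $\gamma'H$ and $\gamma'\Psi$ are $C\gamma\bar\alpha$-psh.

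For an $\alpha_N$-psh function $\psi\le0$ we have, up to a pluripolar set,
$$E\cap\{\psi>-\gamma'K\}\subset\{5\gamma'H<5\gamma'\Psi+\psi\}\subset E^*:=\{H<\Psi\}.$$
Comparing and expanding gives
$$\operatorname{Cap}_N(\gamma'K1_E)\le\nu_N(E^*)+C\gamma\operatorname{Cap}_{2\bar\alpha}(2|v|1_{E^*}).$$
On $E^*$ the hypotheses hold up to a factor $5$, and $K\le5|v|$. By (C1)–(C3), the last term is at most $C\gamma B^s\operatorname{Cap}_0(K1_E)$. Lemma 2.2, with $\Omega=\omega^s$ and $J=(m,N]$, bounds $\nu_N(E^*)$. This proves (i), by dominated convergence on $\Gamma$.

In case (ii) we may take $t\ge\delta^N/\gamma$. The operator $\mathcal T\psi=\delta^{-1}\psi\circ g+u'$ preserves $\omega$-psh functions. Since $g$ is open somewhere, compactness gives $\sup\mathcal T\psi\ge\delta^{-1}\sup\psi-C$. So
$$\tilde w=\sum_{l<N-m}\delta^{l-N}\mathcal T^lw$$
is $\omega$-psh and bounded in $L^1$ by $C$, and $\tilde w(z_N)\le\delta^{-N}W$.

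We may therefore use $\tilde U'=\max(U'_N,10\gamma\tilde w,-R)$, with $R$ large, in the variant of Lemma 2.2. Put $t'=1/(40\gamma)$. The sublevel set of $W$ in that lemma lies over
$$\{\tilde w<-t'\}\subset\{20\gamma\tilde w+10\gamma t'<\tilde U'\}\subset\{\tilde w<-t'/2\}.$$
By comparison and Chebyshev's inequality, its mass for $(\omega+dd^c\tilde U')^{k-s}\wedge\omega^s$ is at most $C\gamma$. This proves (ii). $\square$

### 2.3. Deep passages

In this subsection $h=Q$. Given an algebraic set $Z$, put $\varphi=1+\log^+(1/\operatorname{dist}(\cdot,Z))$, with $\varphi=1$ if $Z$ is empty. The next lemma is a form of the weak dynamical Mordell–Lang theorem (compare [BGT]).

**Lemma 2.4.** *For $\eta>0$ there is an algebraic set $Z\subset I^+_\infty$ with $g(Z)\subset Z$ and the following property. For each large $L$ there is $A$ such that, in any orbit $z_0,\dots,z_L$, at most $\eta L$ indices satisfy $|u(z_l)|>A\varphi(z_0)$.*

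*Proof.* Let $Y\subset I^+$ be irreducible. We show by induction on $\dim Y$ that, for a suitable $Z$, an orbit of length $L$ with $z_0\notin Z$ visits $Y$ at most $\eta L+O(1)$ times.

If $g^p(Y)\subset Y$ for some $p\ge1$, take $Z=\bigcup_{l<p}g^l(Y)$. Otherwise
$$Y'=\{y\in Y:g^p(y)\in Y\text{ for some }1\le p\le2/\eta\}$$
is a proper subvariety. Visits to $Y\setminus Y'$ are more than $2/\eta$ apart, and the induction hypothesis, with a smaller $\eta$, applies to the components of $Y'$.

So we can choose $Z$ such that, for large $L$, an orbit with more than $\eta L$ visits to $I^+$ starts in $Z$. For each set of more than $\eta L$ indices, apply Łojasiewicz's inequality on the projective set of orbits of length $L$. $\square$

We now show that a passage much deeper than $\varphi$ is very unlikely. Put $\rho_j=(\log d)/(100j)$.

**Proposition 2.5.** *There are $Z$ as above and constants $\Lambda,L_1,C_*$ with the following property. For $b\ge1$ put*
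$$L_{j+1}=\Lambda j^2L_j,\qquad t_1=C_*b,\qquad t_{j+1}=\delta^{8L_j}t_j .$$
*Suppose that $|u'(x_l)|\le b$, $\varphi(x_l)\le b$ and $a_l<\infty$ on $E$ for $0\le l\le L_j$. Given a positive function $\kappa_{L_j}$ on $E$, define $\kappa_{l-1}=e^{-\rho_j}\max(a_l,\kappa_l)$. Call $i$ a $j$-peak if $a_i\ge\max(\kappa_i,t_j)$. If every point of $E$ has a $j$-peak in $[L_j/3,2L_j/3]$, then*
$$\operatorname{Cap}_{L_j}(\kappa_{L_j}1_E)\le e^{-2^j}\operatorname{Cap}_0(\kappa_01_E).$$
*The same holds for the sequence stopped at a time $n$, meaning that $\alpha_l=d^{l-n}\alpha_n$ and $a_l=0$ for $l>n$, with hypotheses only for $l\le n$.*

*Proof.* Both (5) and Lemma 2.3 remain valid for a stopped sequence. By (5), $\operatorname{Cap}_{l'}(\kappa_{l'}1_E)\le C\operatorname{Cap}_l(\kappa_l1_E)$ for $l\le l'$. Let $p_j$ be the best constant in the asserted inequality.

*First step: $p_1$ can be made arbitrarily small.* Fix $m$ large. Apply Lemma 2.4 with $\eta=1/(100m)$, and take $L=L_1$ large. By (4), at most $\eta L$ indices satisfy $a_l>CAb$. Call them *hits*.

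Let $i$ be a peak of a given point, and let $A_l=\max(a_i,\dots,a_l)$. Both $A_L$ and $\kappa_L$ are at most $d^{L/100}a_i$. So, for all but $L/50$ values of $l_2\ge i$, we have $A_{l_2+l}\le d^{l/2}A_{l_2}$ for every $l$.

For at least half of the pairs $(l_1,l_2)\in[L/6,L/4]\times[2L/3,5L/6]$, this holds and there is no hit in $(l_1,l_1+m]$ or $(l_2,l_2+m]$. For such a pair and $C_*$ large, $K=\sum_{l_1+m<l\le l_2}a_l$ satisfies $K\ge t_1$ and
$$\sum_{l_1<l\le l_1+m}a_l\le K,\qquad d^{l_2-L}\kappa_L+\sum_{l_2<l\le L}d^{l_2-l}a_l\le Cd^{-m/2}K,\qquad d^{-l_1}K\le\kappa_0 .$$
Apply (5) from $L$ to $l_2$, Lemma 2.3(i) from $l_2$ to $l_1$, and (5) from $l_1$ to $0$. Averaging over the pairs gives
$$p_1\le C\big(\delta^{-m}+d^{-m/2}+o(1)\big)\qquad\text{as }C_*\to\infty .$$

*Second step: induction.* Write $L=L_{j+1}$ and $L'=L_j$. Let $\kappa'\le\kappa$ be defined from $\kappa_L$ with the rate $\rho_j$. The given peak $i$ is also a $j$-peak for $\kappa'$.

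Consider first the points that have another $j$-peak at distance between $2L'$ and $L/10$ from $i$. The two peaks lie in the middle thirds of two disjoint windows of length $L'$, chosen from $C(L/L')^2$ possible pairs. These points contribute at most $C\Lambda^2j^4p_j^2$.

At the other points, $\kappa'_{l-1}\le\max(t_j,e^{-\rho_j}\kappa'_l)$ whenever $2L'\le|l-i|\le L/10$. Also $\kappa'_{i+L/10}\le e^{\rho_{j+1}L/10}a_i$. Hence, for $\Lambda$ large in terms of $d$ and $\delta$,
$$\kappa'_{i+2L'}\le\max\big(t_j,\ e^{2\rho_jL'-(\rho_j-\rho_{j+1})L/10}a_i\big)\le\delta^{-7L'}a_i .$$
Put $K=\sum_{i-2L'<l\le i+2L'}a_l$. The same recursion gives $a_l\le K$ for $i-3L'<l\le i-2L'$. So Lemma 2.3(ii) applies on $[i-3L',i+2L']$, with $m=B=L'$ and $\gamma=\delta^{-L'}$. Finally $d^{3L'-i}K\le\kappa_0$. Using (5) at both ends and summing over $i$, we obtain
$$p_{j+1}\le C\Lambda^2j^4p_j^2+CL_{j+1}^C\delta^{-L_j}.$$
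If $p_1$ is small and $L_1$ is large, induction gives $p_j\le c(j+1)^{-4}e^{-2^j}$ for a small constant $c$. $\square$

### 2.4. Proof of Theorem 2

We prove that, for every $h$ and every $l_0\ge0$,
$$\lim_{t\to\infty}\ \sup_{n\ge l_0}\ \mathbb E\,\nu_n(a_{n-l_0}>t)=0.\tag{6}$$
Since $\mathbb E\,(x_n)_*\nu_n=\lambda^{-n}(f^n)_*\omega^{k-s}\wedge\omega^s$, this and the same statement for $g$ give the theorem. It suffices to treat large $n$.

First let $h=Q$, and fix $\ell_1>2l_0$ large. If $x_{n-l}$ is near $I^-$, then $x_n$ is near $f^l(I^-)$, which has dimension less than $s$. Positive closed currents of dimension $s$ and mass $1$ have uniformly small mass near such a set. So, outside a set of small probability, $|u'(x_l)|$ is bounded for $n-\ell_1\le l\le n$, uniformly in $n$.

Let $\mathcal W$ be a small neighbourhood of $Z$, away from $I^-$. With probability close to $1$, $V$ avoids $\mathcal W$. Let $\ell\ge\ell_1$ be minimal with $x_{n-\ell}\notin\mathcal W$. Constants $C'$ may depend on these choices, but not on $n$ or $\ell$.

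Along the times $(n-\ell,n]$, the map $g$ is uniformly Lipschitz, and $g(Z)\subset Z$. So the hypotheses of Proposition 2.5 hold there with $b=C'\ell$. Let $j$ be minimal with $2^j\ge3\log\ell$. Then $L_j=\ell^{o(1)}$ and $t_j=e^{o(\ell)}$. Put $N=\lfloor\ell/2\rfloor$.

*(a) Some depth in $(n-N,n]$ is at least $t_j$.* Let $a_i$ be the largest one. Apply Proposition 2.5 to the sequence stopped at $n$, on a window centred at $i$, with terminal function $a_i$. Together with (5), this bounds the $\nu_n$-measure of these points by $C\ell e^{-2^j}\le C\ell^{-2}$. The sum over $\ell\ge\ell_1$ is small.

*(b) All these depths are less than $t_j$.* Fix a small $\varepsilon$, and let $\varepsilon_0$ be given by Lemma A.1 for $g$ near $Z$. The graph of $({\rm id},g,\dots,g^l)$ over $Z$ has volume $O(\delta^{(k-s-1)l})$. By [Gr], this bounds the number of separated orbit segments in $Z$. Apply this to blocks of a large fixed length, with $\mathcal W$ small enough. The segments $(x_{n-N},\dots,x_{n-\ell_1})$ then fall into at most $C'e^{\varepsilon N}\delta^{(k-s-1)N}$ classes, within which they stay $\varepsilon_0/2$-close.

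For each class, Lemma A.1, composed with $g^{\ell_1}$, gives a rational map $\hat g$ of degree at most $C'e^{2\varepsilon N}$. It is within $\exp(-e^{\varepsilon N})$ of $g^N$ on the ball of radius $e^{-C'N}$ about each $x_n$ of the class. The sum of the depths is $e^{o(N)}$. So by (D), for large $N$, $f^N$ is $C^1$-close near $x_{n-N}$ to a branch of $\hat g^{-1}$.

Crofton's formula and Bézout's theorem now bound the $\nu_n$-measure of the class by $C'e^{2k\varepsilon N}\lambda^{-N}$. The total in case (b) is at most $C'e^{(2k+1)\varepsilon N}\delta^{-N}$, which is summable in $\ell$.

Thus, outside a set of small probability, we are in case (b) with $\ell$ bounded, and $a_{n-l_0}$ is bounded. This proves (6) for $h=Q$.

For general $h$ and $l_0=0$, the result for $Q$ lets us apply Lemma 2.2 to the last $m$ steps, with $K=t$, $B=1$, $J=\{m\}$ and $\Omega=\omega^s$. The upper limit in (6) is then at most $C\delta^{-m}$ for every $m$. For general $l_0$, replace $h$ by $Q\cdot(h\circ F'^{l_0})$. $\square$

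## 3. Intersections of the iterates of two planes

### 3.1. Size of the sheets

From now on, a *mean* is an average over $V$ and over $1\le n\le i$, with $i\to\infty$ along a subsequence. We use the same convention for $V'$.

Choose generic affine coordinates $\mathbb C^s\times\mathbb C^{k-s}$. Almost surely, the first component of $x_n$ extends to a holomorphic map $\pi_n:V\to\mathbb P^s$ of algebraic degree $d^n$. Let $V_0$ be the complement of its critical and polar divisors. Consider the Stein Riemann domain over $\mathbb C^{s+1}$
$$\{(\xi,\zeta)\in V_0\times\mathbb C:\ |\zeta|^2(1+|x_n(\xi)|^2)<1\}.$$
Let $\operatorname{rad}_n(\xi)$ be the minimum of $1$ and the boundary distance at $(\xi,0)$. If $\operatorname{rad}_n(\xi)\ge r$, the sheet of $x_n$ at $\xi$ is a graph over a ball of radius $r/2$, bounded by $2/r$.

**Lemma 3.1.** *The function $\log\operatorname{rad}_n$ is a difference of two functions that are psh relative to a Kähler form in the class of $C\alpha_n$. The subsequence and the coordinates can be chosen so that the mean of $\nu_n(\operatorname{rad}_n<r)$ is arbitrarily small for small $r$ and large $i$. The same holds for $g$.*

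*Proof.* Put $\Psi=2\log\|\operatorname{Jac}\pi_n\|-\frac12\log(1+|x_n|^2)$. The inverse function theorem gives $\operatorname{rad}_n\ge ce^\Psi$, with $c$ depending on $x_n$. By Oka's theorem, $-\log\operatorname{rad}_n$ is psh on $V_0$. So $\Psi$ and $\Psi-\log\operatorname{rad}_n$ extend to $V$ as quasi-psh functions of the required class.

For the second assertion we follow [Di]. The mean of $\pi_n^*\omega^s$ over all linear projections is $\alpha_n^s$. Above a generic line, $\pi_n$ is a covering of degree $\lambda^n$, with at most $(s+1)\lambda^n$ ramification points and with $\alpha_n$-area $\lambda^n$. Average over the lines and over their discs of radius $r$. A proportion $1-O(r)$ of the inverse branches extend to the disc with area at most $r$, and so have small diameter on the half disc.

By the Sibony–Wong theorem [SW], a germ with this property in half of the directions extends, with small image, to a ball of radius $cr$. Hence, uniformly in $n$ and $V$, most points lie on smooth sheets of definite size.

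Take a subsequence along which the mean laws of the tangent planes converge. For generic coordinates, the limit law gives no mass to points at infinity or to planes that are not graphs over $\mathbb C^s$. The assertion follows. $\square$

Now take $h$ divisible by $P$, by $Q$ and by the $k+1$ homogeneous coordinates. This section proves the following statement.

**Proposition 3.2.** *Let $c_0>0$. Take $M$ large, then $K$ large, and then any $r>0$. There are a multiple $N$ of $M$ and $c>0$ with the following property. Let $\chi$ be a smooth function, and let $j\le n$ be large in terms of $\chi$ and $K$. Suppose that*
$$\nu_{n+M}\big(\operatorname{rad}_n\ge r,\ \ \chi(x_{n-j})\ge\tfrac12,\ \ a_l\le K\text{ for }n\le l\le n+M\big)\ge c_0,$$
*and that the same holds for $(g,V',n',\chi',j')$. Then there are at least $c\lambda^{n+n'}$ pairs $(\xi,\xi')\in V\times V'$ with*
$$x_{n+N}(\xi)=y_{n'+N}(\xi'),\qquad\chi(x_{n-j}(\xi))\ge\tfrac14,\qquad\chi'(y_{n'-j'}(\xi'))\ge\tfrac14 .$$
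*These intersections are uniformly isolated: both sheets are smooth of definite size, and in any limit, as $n,n',V,V'$ vary, the intersection point remains isolated.*

We take $n$ and $n'$ as the origins of time. The constants below are chosen in the order $c_0,R,\eta,m,M,K,r,\varepsilon,\varepsilon_0,N$.

### 3.2. Orbits that stay away from the critical set

Put
$$e=\log^+(r/\operatorname{rad}_0)+\max(2K-4K\chi(x_{-j}),0).$$
For large $j$, this is a difference of two functions psh relative to a form in the class of $C\alpha_0$. Where $e\le K$, we have $\operatorname{rad}_0\ge r\exp(-K)$ and $\chi(x_{-j})\ge1/4$.

A *constraint of date $l$* is an inequality of one of three kinds:

- $a_l\le t$;
- $v\le-t$, where $v\le0$ is continuous and $\alpha_l$-psh;
- $e\le t$, in which case $l=0$.

The amount by which a constraint fails has the form $H-\Psi$, with $H,\Psi$ quasi-psh. In the first two cases $H=\max(w(x_l),-t)$ or $H=\max(v,-t)$, and we attach to the constraint the current $S=\alpha_l+dd^cH$. In the third case the corresponding current $S$ has class $C\alpha_0$. There we truncate $H$ far below, which does not affect the compact set defined by the constraints.

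Let $E$ be defined by constraints of dates $l\le n$, with at most three per date. Given $T$, let $E^+$ be obtained by relaxing each constraint of date $l$ by $2T\eta^{-1}d^{(l-n)/2}$. Let $\psi_1\le0$ and $-T\le\psi_2\le0$ be bounded $\alpha_n$-psh functions. Comparison on the set $\{\eta\sum d^{(n-l)/2}(H-\Psi)+\psi_2<\psi_1+T\}$ gives
$$\int_{E\cap\{\psi_1>-T\}}(\alpha_n+dd^c\psi_1)^s\le\int_{E^+}\Big(\alpha_n+dd^c\psi_2+\eta\sum d^{(n-l)/2}S\Big)^s,\tag{7}$$
where the sums run over the constraints.

Let $(K_l)$ be nondecreasing, with $K_0=K$ and $K_{l+M}\le2K_l$. Put $E_M=\{e\le0,\ a_l\le K\text{ for }0\le l\le M\}$ and $v_0=-K_M$.

**Lemma 3.3.** *For $n=M,3M,5M,\dots$ there are sets $E_n$, and continuous $\alpha_{n-M}$-psh functions $v_{n-M}\le0$, such that:*

*(a) $E_{n+2M}$ is obtained by relaxing the constraints of $E_n$ once or twice, with $T=CK_n$, and adding the constraints $a_l\le K_n$ for $n\le l\le n+2M$ and $v_{n+M}\le-\frac34K_{n+2M}$;*

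*(b) $\nu_{n+2M}(E_{n+2M})\ge\frac12\nu_n(E_n)$;*

*(c) $\operatorname{Cap}_{n-M}(K_n1_{\{v_{n-M}<-K_n/4\}})\le R\,\nu_n(E_n)$.*

*Proof.* For $n=M$, (c) holds if $R\ge1/c_0$. Suppose that the sets are constructed up to time $n$.

*First step: the error in (7).* Let $E'$ be obtained from $E_n$ by at most three relaxations, with $T\le M^2K_n$. The relaxations decrease geometrically with the age of the constraint. So, for $M$ large, $e\le K$ on $E'$. For each stage $n_1\le n$ we also have, on $E'$,
$$v_{n_1-M}\le-K_{n_1}/2,\qquad\sum_{n_1-M\le l\le n}d^{\,n_1-M-l}t_l\le CK_{n_1},$$
where $t_l$ is the largest threshold of date $l$.

Let $\beta$ be the sum of $\alpha_n$ and at most $k+1$ currents $d^{n-l}S$ of the first two kinds, with dates $l\ge l_0$. Take the last stage $n_1\le n$ with $n_1-M\le l_0$. Then (C2), (c) and (b) give
$$\operatorname{Cap}_\beta(2T1_{E'})\le C\operatorname{Cap}_{n_1-M}(K_{n_1}1_{E'})\le CR\,2^{(n-l_0)/M}\nu_n(E_n).\tag{8}$$

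Expand the right side of (7) and divide by $\int\alpha_n^s$. A term with such factors, of dates $l_1,\dots,l_p$, is at most $C\eta^p\prod_id^{(l_i-n)/2}$ times the right side of (8), with $l_0=\min l_i$. The terms involving the constraint on $e$ have total mass at most $C\eta d^{-n/2}$. Write ${\rm MA}(\psi)$ for the probability measure proportional to $(\alpha_n+dd^c\psi)^s$. Summing, we get, for $E=E_n,E_n^+,E_n^{++}$,
$${\rm MA}(\psi_1)(E\cap\{\psi_1>-T\})\le{\rm MA}(\psi_2)(E^+)+C\eta R\,\nu_n(E_n).\tag{9}$$
We choose $\eta$ so that $C\eta R^2\le1/10$.

*Second step: the next $2M$ iterates.* Take $T=CK_n$ so that $|w|\le K_n$ implies $|u|\le T/4$. With a regularized maximum, define
$$\tilde U_0=0,\qquad\tilde U_{l+1}=\widetilde{\max}\,(u+d^{-1}\tilde U_l\circ f,\,-T).$$
These functions are smooth and $\omega$-psh. The forms $\Omega_l=(\omega+dd^c\tilde U_l)^s$ have $C^1$ norm at most $Ce^{ClT}$. Let $\tilde\nu={\rm MA}(\tilde U_{2M}\circ x_n)$, and let $E^{(i)}$ be the $i$-th relaxation of $E_n$. By (9) and (8),
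$$\tilde\nu(E^{(1)})\ge\tfrac9{10}\nu_n(E_n),\qquad\tilde\nu(E^{(3)})\le CR\,\nu_n(E_n).$$
So $\tilde\nu(E^{(i+1)})\le C\sqrt R\,\tilde\nu(E^{(i)})$ for $i=1$ or $i=2$. Fix this $i$.

Consider the points of $E^{(i)}$ for which $l\in[n,n+2M]$ is the first time with $a_l>K_n$. There, $\tilde\nu$ is the normalized form $x_l^*\Omega_{n+2M-l}$. Apply Lemma 2.2 on $[l-M,l]$, with $t=K_n$, $J=\{l\}$ and $B=CM/\eta$. By (5) and (c), the capacity that appears is at most $CR\,\nu_n(E_n)$.

On each compact set off a fixed hypersurface, $\Omega_p=\lambda^{-p}(f^p)^*\omega^s$ for large $K$. By the degree formula of §2.1,
$$\int(g^M)^*\omega^{k-s}\wedge\lambda^{-p}(f^p)^*\omega^s=\lambda^M=\int(g^M)^*\omega^{k-s}\wedge\Omega_p .$$
Hence the integral over $\{W<-t/8\}$ in Lemma 2.2 tends to $0$ as $K\to\infty$. Summing over $l$, these points have $\tilde\nu$-measure at most
$$CR(M/\eta)^C(\delta^{-M}+o(1))\,\nu_n(E_n)\le\tfrac1{10}\nu_n(E_n).$$

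Let $E''$ be the rest of $E^{(i)}$. On it $\tilde\nu=\nu_{n+2M}$, and $\nu_{n+2M}(E'')\ge\frac45\nu_n(E_n)$. By (5) and (9),
$$\operatorname{Cap}_{n+M}(K_{n+2M}1_{E''})\le C\operatorname{Cap}_n(T1_{E^{(i)}})\le C\sqrt R\,\nu_{n+2M}(E'').$$
Take the function given by (C3) for the left side, approximate it from above by smooth $\alpha_{n+M}$-psh functions, and subtract a small constant. This gives $v_{n+M}$ whose constraint keeps nine tenths of the measure of $E''$, and for which (c) holds with constant $C\sqrt R$. It suffices to have chosen $R\ge C^2$. $\square$

### 3.3. Almost intersections

Let $N$ be a large odd multiple of $M$. Apply Lemma 3.3 to $V$ and to $V'$, with $K_l=K\max(1,2^{(l-N)/M}N)$. Fix a large constant $C_1$ depending only on $f$ and $h$, and put $T=CC_1MK_N/\eta$. Thus $T=O(N)$.

Let $\pi:\mathcal J\to\mathbb P^k\times\mathbb P^k$ be the $\mathbb P^1$-bundle whose fibre over $([z],[z'])$ is the line of points $[az:bz']\in\mathbb P^{2k+1}$. Let $\Theta$ be the pull-back of the Fubini–Study form of $\mathbb P^{2k+1}$. By unitary invariance, $\pi_*\Theta^{p+1}=\sum_i\omega^i\otimes\omega^{p-i}$. Put
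$$\psi_T=\widetilde{\max}\Big(\log\frac{\|z-z'\|}{2\|(z,z')\|},\,-T\Big),\qquad\mathcal K=\pi_*(\Theta+dd^c\psi_T)^{k+1}.$$
The equation $z=z'$ has $k+1$ components, so $\mathcal K$ is supported within $Ce^{-T}$ of the diagonal. It is smooth, positive, closed and cohomologous to the diagonal, and $\|\mathcal K\|_{C^1}\le e^{CT}$. Let $\sigma$ be the probability measure on $V\times V'$ proportional to $(x_N,y_N)^*\mathcal K$.

**Lemma 3.4.** *There is a set $\mathcal N\subset\operatorname{supp}\sigma$ with $\sigma(\mathcal N)\ge\frac12c_0^2\,2^{-N/M}$ on which the following hold for both factors:*

- *$e\le K$;*
- *$\sum_{l\le N}a_l\le T/C_1$;*
- *$a_l\le CK/\eta$ for $l\le N-N_1$, where $N_1=O(\log N)$.*

*Proof.* Let $E,E'$ be the two sets at time $N$, and let $\mathfrak m\ge c_0^22^{-N/M}$ be the product of their measures. Perform the comparison (7) on the pull-back of $\mathcal J$ to $V\times V'$. Use the form $\Theta$, the functions $\psi_1=0$ and $\psi_2=\psi_T$, and the constraints of both factors. After normalization, it reads $\mathfrak m\le\sigma(E^+\times E'^+)+\text{error}$.

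Consider an error term not involving the functions $e$. Up to its coefficient, it is bounded by the integral of $(\Theta+\beta+\beta'+dd^c\psi_T)^{k+1}$ over $\pi^{-1}(E^+\times E'^+)$, with $\beta,\beta'$ as in (8). The proof of (C4), together with $\pi_*\Theta^{p+1}\le(\beta+\beta')^p$, bounds this normalized integral by
$$C\operatorname{Cap}_\beta(2T1_{E^+})\operatorname{Cap}_{\beta'}(2T1_{E'^+}).$$
The remaining terms have total mass at most $C\eta2^{-N/2}$. Summing as for (9), the error is at most $C\eta R^2\mathfrak m\le\mathfrak m/10$.

On $E^+\times E'^+$, the first and third properties hold. If $m$ is large in terms of $\eta$, we also have $\sum_{l\le N-m}a_l\le T/(2C_1)$. It remains to remove the pairs whose depths at the last $m$ times add up to more than $K_N$.

Apply Lemma 2.2 to $f\times g$ on the last $M$ steps, with $\Omega=\mathcal K$, $t=K_N$ and $B=CM/\eta^2$. By (C4) and (c), the capacity is at most $CR^2\mathfrak m$. By the degree formula,
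$$\int\omega_J\wedge(\omega_0+\omega_J)^{k-1}\wedge\mathcal K\le C^m2^{-M}\lambda^{2M},\qquad\int\omega_0^k\wedge\mathcal K\le\Big(\binom ks+C2^{-M}\Big)\lambda^{2M}.$$
As $N\to\infty$, $\mathcal K$ converges to the diagonal. The part of the diagonal outside the relevant hypersurfaces already has $\omega_0^k$-mass at least
$$\binom ks\int(g^M)^*\omega^{k-s}\wedge(f^M)^*\omega^s=\binom ks\lambda^{2M}.$$
So the integral over $\{W<-t/8\}$ is at most $C2^{-M}\lambda^{2M}$ for large $N$. The removed pairs have measure at most $C^mR^2(M/\eta)^C2^{-M}\mathfrak m\le\mathfrak m/10$. $\square$

### 3.4. Proof of Proposition 3.2

We show that most almost intersections lie near true ones. Put $\mathcal D=\lambda^{n+n'+2N}$, where $n,n'$ are the original times.

Let $\zeta$ range over the $2(k+1)(N+1)$ functions on $V\times V'$ obtained by evaluating an affine coordinate, or $h$, at some $x_l$ or $y_l$ with $0\le l\le N$. For $p\in\mathcal N$, let $\mathcal C_\rho(p)$ be the set of pairs on the same two sheets as $p$ at time $0$ with $|\log(\zeta/\zeta(p))|<\rho$ for every $\zeta$. For small $\rho$, the sheets identify this *cell* with a bounded open subset of $\mathbb C^s\times\mathbb C^{k-s}$.

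Fix a small $\varepsilon$ and put $q=e^{2\varepsilon N}$. Apply Lemma A.1 up to time $N-N_1$, and compose with the remaining $N_1$ iterates. This gives $\varepsilon_0>0$, independent of $N$, such that on $\mathcal C_{100\varepsilon_0}(p)$ every $x_l$ and $y_l$ is approximated by a rational map of degree at most $q$. The error is less than $e^{-CT}$ for any prescribed $C$, once $N$ is large. By (D), the approximation is also $C^1$ on smaller cells. We denote approximants by hats. Bézout's theorem gives
$$\sigma(\mathcal C_{20\varepsilon_0}(p))\le2q^k/\mathcal D.\tag{10}$$

Put $\Phi=x_N-y_N$. After a tiny perturbation, $\hat\Phi$ is dominant. Let $\mathcal O$ be the component of $\{|\hat\Phi|<e^{-T/2}\}\cap\mathcal C_{\varepsilon_0}(p)$ containing $p$. Fix a generic $z_*$ with $|z_*|<e^{-T/2}$. From each generic point $p'\in\mathcal O$, lift the segment $[\hat\Phi(p'),z_*]$ by $\hat\Phi$. Call $p$ *good* if every $\log\hat\zeta$ varies by less than $q^{-2k}$ along all these lifts, and *bad* otherwise.

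*Good points.* The point $z_*$ has at most $(2q)^k$ preimages. Since $\mathcal O$ is connected, each $\log\hat\zeta$ varies by $O(q^{-k})$ on it. So $\mathcal O$ is relatively compact in the cell, and $\hat\Phi$ maps it properly onto the ball. By Rouché's theorem, $\Phi$ vanishes somewhere in $\mathcal O$. The component of $\{|\Phi|<e^{-T}\}$ through this zero lies in $\mathcal O$.

For fixed $N$, these zeros are uniformly isolated. Indeed, the sheets at time $0$ form a normal family, and the depths are bounded. If a limit zero were not isolated, a path of zeros would join it to the boundary of the limit cell $\mathcal C_{2\varepsilon_0}$. Along this path the approximating maps would satisfy $|\Phi|<e^{-T}$, a contradiction.

*Bad points.* Some $\log\hat\zeta_0$ varies by $q^{-2k}$ along a lifted arc in $\mathcal C_{2\varepsilon_0}(p)$. This arc lies on an algebraic curve of degree at most $q^C$, which $\hat\Phi$ maps to a line through $z_*$. Let $\tau$ be an affine coordinate on that line vanishing at $z_*$.

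On the normalized curve, consider the critical points of $\hat\zeta_0$ and the zeros and poles of $\tau$ and of all the $\hat\zeta$. There are at most $q^C$ of them. So some point of the arc is the centre of a disc of radius $q^{-C}$, in the coordinate $\log\hat\zeta_0$, that contains none of them. On this disc, $\tau$ and the $\hat\zeta$ are zero-free and at most $q^C$-valent.

A zero-free $A$-valent function $\phi$ on the unit disc satisfies $|(\log\phi)'(0)|\le CA$, by Bloch's theorem for $\log\phi$. So, after increasing the exponent $C$, our disc lies in $\mathcal C_{4\varepsilon_0}(p)$, and $|\Phi|\le Ce^{-T/2}$ on it. By Rouché's theorem it contains a point $(\xi,\xi')$ at which $\log\zeta_0$ belongs to a fixed lattice of mesh $q^{-C}$. Call this point a *witness* of $p$. Since $|\log|\zeta_0||\le CT$, all witnesses lie on at most $q^C$ fixed hypersurfaces $\{\zeta_0={\rm const}\}$.

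Take a maximal family of bad points, none lying in the cell $\mathcal C_{20\varepsilon_0}$ of another. By symmetry, we count those for which $\zeta_0$ is a function on $V$. Sort their witnesses according to:

- the hypersurface $Y\subset V$, with at most $q^C$ choices;
- the values of the $\log\zeta$ at times $l>N-N_1$, to within $\varepsilon_0$, with $e^{O(\log^2N)}\le q$ choices;
- a small piece of sheet containing $\xi'$ at time $0$, with $O(\lambda^{n'})$ choices.

By (D), for $C_1$ large, $x_{2N-l}(\xi)$ is within $e^{-T/4}$ of $y_l(\xi')$. So two witnesses in one class either lie on different sheets of $x_0$, or have orbits $x_0,\dots,x_{2N}$ that separate by a distance independent of $N$. As in [Gr], Lelong's inequality bounds their number by a multiple, independent of $N$, of
$$\int_Y\Big(\sum_{l=0}^{2N}\alpha_l\Big)^{s-1}\le Cd^{-N}\lambda^{n+2N}.$$
Here we used that the class of $Y$ is at most $C\alpha_N$.

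By (10), the bad points have $\sigma$-measure $O(q^C2^{-N})$. For small $\varepsilon$ and large $N$, this is less than $\sigma(\mathcal N)/2$. Fix such an $N$. By (10) again, a maximal separated family of good points has at least $\sigma(\mathcal N)\mathcal D/(4q^k)$ elements.

They give distinct intersections. These satisfy the inequalities on $\chi,\chi'$ after removing a negligible part of them, as we now check. The threshold of $e$ has been relaxed by at most $K/2$ for large $M$, so $\chi(x_{-j})\ge3/8$ on $\mathcal N$. Also $\int\alpha_{-j}\wedge\alpha_0^{s-1}=d^{-j}\lambda^n$. By the small-energy estimate (E) of the Appendix, $\chi(x_{-j})$ oscillates by less than $1/8$ on all but $o(\lambda^n)$ of the small pieces of sheet, as $j\to\infty$. For fixed $N$, each pair of pieces carries a bounded number of separated points. The same applies to $\chi'$. $\square$

## 4. The equilibrium measure

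### 4.1. Construction of the measure

A *type* consists of an affine chart $\mathbb C^s\times\mathbb C^{k-s}$ from a countable dense family, a rational ball $\mathbb B\subset\mathbb C^s$, and an integer bound. A *plaque* of this type at time $n$ is an open subset of $V$ that $x_n$ maps biholomorphically onto the graph of a map $2\mathbb B\to\mathbb C^{k-s}$ satisfying the bound. Its *core* is the part above $\mathbb B$. There are at most $\lambda^n$ plaques of each type, and their graphs lie in a compact space.

Along a subsequence, the means of $\lambda^{-n}\sum_{\rm plaques}\delta_{\rm graph}$ converge, for every type, to a finite measure $\tau$. Define $\tau'$ likewise from $V'$.

**Lemma 4.1.** *For $\tau$-almost every graph $D$, we have $D\cap I^+_\infty=\varnothing$. Moreover, for large $j$, $g^j|_D$ is holomorphic on the core, with derivative $O(jd^{-j/2})$. The symmetric statement holds for $\tau'$.*

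*Proof.* Put $\psi_t=\frac12\max(U_j,-2t)$, so that $\{U_j<\psi_t-t/2\}=\{U_j<-t\}$. By comparison on $V$, the normalized mass of $x_n^*(\omega+dd^c\psi_t)^s$ on this set is at most $\nu_{n+j}(U_j(x_n)<-t)$. By (6),
$$\int d\tau(D)\int_{D\cap\{U_j<-t\}}(\omega+dd^c\psi_t)^s\longrightarrow0\qquad(t\to\infty).$$
Suppose that $D$ meets the poles of $U_j$ in a set of codimension $p$ in $D$. By King's formula [De, Ch. III], $(\omega+dd^cU_j)^p\wedge\omega^{s-p}$ charges that set. The inner integral then has positive lower limit. So Fatou's lemma gives the first assertion.

Next, $\lambda^{-n}\int\alpha_{n-j}\wedge\alpha_n^{s-1}=d^{-j}$. Hence $\int d\tau\int_D(g^j)^*\omega\wedge\omega^{s-1}\le d^{-j}$. For almost every $D$ the inner integral is $O(j^2d^{-j})$, and (E) applies. $\square$

For generic $V,V'$, the equation $x_n(\xi)=y_{n'}(\xi')$ has $\lambda^{n+n'}$ solutions. Each defines an orbit $(z_l)_{l\in\mathbb Z}$ with $z_0=x_n(\xi)$. Its *record* consists of this orbit and two *marks* for each time $l$ and each type. The first mark is the graph of the plaque at time $n+l$ whose core contains $\xi$, or a symbol $\varnothing$ if there is none. The second is defined likewise from $\xi'$.

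Records form a compact metrizable space. Choose $n,n'\le i$, the planes $V,V'$ and the solution at random. Along a subsequence, the laws of the records converge to a shift-invariant probability $\mathbf P$. The law of $z_0$ is a cluster value of (3).

Let $\mathcal G$ be the set of records for which, for some types, $z_0$ is an isolated intersection point of the cores of the two marks at time $0$. By (6) and Lemma 3.1, the hypotheses of Proposition 3.2 hold with $\chi=\chi'=1$ for a positive proportion of the choices. Here we use that $\nu_{n+M}\le e^{CMK}\nu_n$ where the depths are at most $K$. Therefore $\mathbf P(\mathcal G)>0$.

**We define $\mu$ as the normalized law of $z_0$ on the union of all the shifts of $\mathcal G$.**

Near a record of $\mathcal G$, each pair of graphs has a bounded number of intersections near $z_0$. So the law of the pair of marks is locally bounded by a multiple of $\tau\otimes\tau'$. In particular, Lemma 4.1 holds almost surely on $\mathcal G$.

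By recurrence, almost every orbit that meets $I^+$ does so at arbitrarily large times, and then $z_0\in I^+_\infty$. So almost every orbit in $\mathcal G$ avoids $I^+$, and likewise $I^-$. Thus $\mu$ is $f$-invariant and gives no mass to the critical sets.

### 4.2. Hyperbolicity, mixing and entropy

**Hyperbolicity.** Let $E^u$ and $E^s$ be the spaces of vectors contracted exponentially by the iterates of $g$ and of $f$ respectively. They are invariant. By Lemma 4.1, on $\mathcal G$ they contain the tangent spaces of the two marks.

Consider a set of positive measure on which both contractions are uniform. After a long return to it, a vector of $E^u\cap E^s$ would be both contracted and expanded. Hence $E^u\cap E^s=0$ almost everywhere. So these spaces are the tangent spaces of the marks, and the third assertion of Theorem 1 follows from Lemma 4.1.

In particular, the intersections are almost surely transverse. So $\mathcal G$ is covered, up to a null set, by countably many *rectangles*. A rectangle is an open set of records defined by $(D,D')\in\mathcal U\times\mathcal U'$ and $z_0\in O$, where each such pair of cores meets exactly once in the open set $O$, transversally. On a rectangle, the law of $(D,D')$ is exactly $\tau\otimes\tau'$.

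**Mixing.** We use Coudène's theorem [Co]. It says that, for an invertible map of a metric space preserving a finite measure, every weak $L^2$ limit of $\phi\circ f^n$ is constant on stable sets and on unstable sets, outside a null set.

By Lemma 4.1 and Fubini's theorem, a function with these two properties is almost everywhere constant on each rectangle. So such functions generate an atomic $\sigma$-algebra, whose atoms are permuted periodically by $f$. We must show that there is only one atom.

Take two rectangles of positive measure, lying in atoms $A,A'$ with a common period $p$. Let $\chi,\chi'$ be smooth $L^1(\mu)$-approximations of $1_A,1_{A'}$. If $j$ is a large multiple of $p$, Lemma 4.1 shows that $\chi\circ g^j>1/2$ on the cores of most graphs $D$ of the first rectangle.

These cores have positive mass for both $\omega^s$ and $f^*\omega^s$. Hence, for $\iota=0$ and $\iota=1$, the mean of
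$$\nu_{n+M}\big(\chi(x_{n+M-\iota-j})>\tfrac12\big)$$
is eventually at least $3c_0$, where $c_0>0$ depends only on the rectangles. The same holds for $\chi'$ and the second rectangle.

Take $M$ a large multiple of $p$. Choose $K$ and $r$ by (6) and Lemma 3.1, so that the other conditions of Proposition 3.2 remove at most $c_0$ from these means. The proposition gives
$$\mathbf P\big(\mathcal G,\ \chi(z_{M-N-j-\iota})\ge\tfrac14,\ \chi'(z_{N-M+j})\ge\tfrac14\big)\ge c,$$
with $c>0$ independent of $\chi$, $\chi'$ and $j$. For good enough approximations, this forces $A'=f^\iota(A)$. It holds for both values of $\iota$, so $A'=A=f(A)$. There is therefore one atom, and $\mu$ is mixing.

**Entropy.** By [Gu] and [DS1], $h_\mu(f)\le h_{\rm top}(f)\le\log\lambda$. For the lower bound, fix a rectangle $\mathcal R$ of positive measure and a large constant $A$. We consider plaques of the first type of $\mathcal R$.

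Call a plaque at time $n$ *contracting* if the integral of $\alpha_{n-l}\wedge\alpha_n^{s-1}$ over it is at most $Al^2d^{-l}$ for all $1\le l\le n$. By (E), for $l\ge l_1$ large, its core meets the core of at most one plaque of time $n-l$, its *parent*.

Call a plaque at time $n$ *moderate* if, for each $l\ge l_1$, it is the parent of at most $Al^2\lambda^l$ contracting plaques of time $n+l$. By Markov's inequality, all but $C\lambda^n/A$ plaques are contracting and moderate. Add this property to the marks and pass to a further subsequence. For large $A$, the open subset $\mathcal R'\subset\mathcal R$ where it holds has positive measure.

Fix $\varepsilon>0$. Increase $l_1$ so that $Al^2\le2^l$ for $l\ge l_1$, and so that $l_1^{-1}\log l_1\le\varepsilon$. Cut each orbit starting in $\mathcal R'$ into *stretches*, each ending at the first return to $\mathcal R'$ after at least $l_1$ steps.

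Call a stretch *regular* if its length is at most $l_2$ and it stays in a fixed open set, relatively compact in the complement of the critical sets. By the ergodic theorem, these data can be chosen so that, for most records of $\mathcal R'$, irregular stretches occupy a proportion less than $\varepsilon$ of the time.

Choose a finite partition of $\mathbb P^k$ with $\mu$-negligible boundaries and very small diameter. At the start of a regular stretch, the plaque and the element of the partition then determine the plaque at its end. Indeed, two points with the same data are joined by a short path in the plaque, and its image remains short.

By the Shannon–McMillan–Breiman theorem, for large $L$ an open set of records of measure at least $\mathbf P(\mathcal R')/2$ has the following properties:

- a stretch ends at a time $L'\in[L,(1+\varepsilon)L]$;
- the irregular stretches before $L'$ have total length at most $2\varepsilon L$;
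- the itinerary up to time $(1+\varepsilon)L$ belongs to a list of $e^{(h_\mu+C\varepsilon)L}$ words.

So, for some $n,n',V,V'$, at least $\frac13\mathbf P(\mathcal R')\lambda^{n+n'}$ solutions have these properties.

We count them. The stretches, their regularity and the itinerary can be chosen in $e^{(h_\mu+C\varepsilon)L}$ ways. There are at most $\lambda^n$ initial plaques. A regular stretch determines the next plaque, and an irregular one of length $l$ leaves at most $(2\lambda)^l$ choices. Finally, the solution is determined by its last plaque and by one of at most $\lambda^{n'-L}$ plaques of $V'$. Thus
$$\tfrac13\mathbf P(\mathcal R')\le e^{(h_\mu+C\varepsilon)L}\lambda^{-L}.$$
Letting $L\to\infty$ and then $\varepsilon\to0$ gives $h_\mu(f)=\log\lambda$.

**Algebraic subsets.** Suppose that $\mu$ charges a proper irreducible subvariety $Y$, of minimal dimension $p$. Its distinct images overlap in null sets, so $Y$ is periodic. By mixing, it is invariant and has full measure. The $q$-th dynamical degree of $f|_Y$ is at most $\min(d^q,\delta^{p-q})<\lambda$. By [DS1], applied on a desingularization of $Y$, we get $h_\mu(f)<\log\lambda$, a contradiction. This completes the proof of Theorem 1. $\square$

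## Appendix. Capacities and approximation

### A.1. Definition and properties of the capacities

We refer to [GZ] for Bedford–Taylor theory. Let $Y$ be a compact Kähler manifold of dimension $p$. Let $\alpha$ be a positive closed $(1,1)$-current with continuous potentials and $\int\alpha^p>0$. The *comparison principle* states that, for bounded $\alpha$-psh functions,
$$\int_{\psi_2<\psi_1}(\alpha+dd^c\psi_1)^p\le\int_{\psi_2<\psi_1}(\alpha+dd^c\psi_2)^p .$$
It also holds for lower powers wedged with a smooth positive closed form. Unbounded functions are handled by truncation.

For a Borel function $K\ge0$, define the following weighted Monge–Ampère capacity:
$$\operatorname{Cap}_\alpha(K)=\sup\Big\{\frac{\int_{\psi>-K}(\alpha+dd^c\psi)^p}{\int\alpha^p}:\ \psi\le0\text{ bounded and }\alpha\text{-psh}\Big\}.$$
It is at most $1$ and increases with $K$. As a function of $E$, $\operatorname{Cap}_\alpha(K1_E)$ is a supremum of measures, so it is subadditive and inner regular.

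**(C1)** *For $A\ge1$, $\operatorname{Cap}_\alpha(AK)\le A^p\operatorname{Cap}_\alpha(K)$.* Test with $\psi/A$.

**(C2)** *If $\alpha'=a(\alpha+dd^cb)$ with $a>0$ and $b\le0$ continuous, then $\operatorname{Cap}_{\alpha'}(K1_E)\le\operatorname{Cap}_\alpha((K/a+|b|)1_E)$.* Test with $b+\psi/a$.

**(C3)** *If $K$ is bounded and upper semicontinuous, there is an $\alpha$-psh function $v$ with $-\sup K\le v\le0$, with $v\le-K$ outside a pluripolar set, and with*
$$\operatorname{Cap}_\alpha(|v|)\le\frac{\int_{v<0}(\alpha+dd^cv)^p}{\int\alpha^p}\le2^p\operatorname{Cap}_\alpha(K).$$
Take the regularized envelope of the $\alpha$-psh functions below $-K$. The first inequality is the comparison principle. By balayage, the Monge–Ampère measure of $v$ vanishes on the open set $\{v<-K\}$. On the rest of $\{v<0\}$ we have $v>-2K$, so (C1) gives the second inequality.

**(C4)** *For compact sets $E,E'$ and a constant $T>0$,*
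$$\operatorname{Cap}_{\alpha+\alpha'}(T1_{E\times E'})\le C\operatorname{Cap}_\alpha(T1_E)\operatorname{Cap}_{\alpha'}(T1_{E'}).$$
Take $v,v'$ from (C3). Up to a pluripolar set,
$$(E\times E')\cap\{\psi>-T\}\subset\{v+v'<\psi-T\}\subset\{v<0\}\times\{v'<0\},$$
and the comparison principle applies.

### A.2. Additional properties

We use the standard small-energy estimate.

**(E)** *If a meromorphic map $\phi:2\mathbb B\dashrightarrow\mathbb P^k$ has sufficiently small energy $\int\phi^*\omega\wedge(dd^c|z|^2)^{s-1}$, then it is holomorphic on $\mathbb B$, and $\|D\phi\|^2$ is bounded there by a multiple of the energy.*

Indeed, $\phi^*\omega$ has Lelong number at least $1$ at an indeterminacy point, and the bound on the derivative is the $\varepsilon$-regularity theorem for harmonic maps [Sc].

The last lemma is a holomorphic substitute for Yomdin's reparametrization.

**Lemma A.1.** *Let $\phi_1,\dots,\phi_N$ be holomorphic $L$-Lipschitz maps, with $L\ge1$, defined on balls of radius $r$ and fixing $0$. For $\varepsilon>0$ there is $\varepsilon_0>0$, depending only on $r,L,\varepsilon$, with the following property. For every $T\ge1$, some polynomial map of degree at most $Te^{\varepsilon N}$ is within $Ne^{-T}$ of $\phi_N\circ\dots\circ\phi_1$ at all points whose orbit stays in the ball of radius $\varepsilon_0$.*

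*Proof.* Rescale so that $\varepsilon_0$ becomes $1$ and $r$ becomes a large number $R$. Put $A=\varepsilon^{-1}\log(2L)$. Let $\Pi$ be a polynomial map of degree at most $D$, where $D\ge1$, bounded by $e^{AD}$ on the unit ball. By Bernstein's inequality, $|\Pi\circ\phi_l|\le e^{AD}(L\rho)^D$ on the ball of radius $\rho\in[1,R]$.

On the unit ball, the Taylor polynomial of $\Pi\circ\phi_l$ of degree $D'=(1+\varepsilon)D$ therefore has error at most $2(e^ALR^{-\varepsilon})^D\le e^{-D}$, for large $R$. It is bounded there by $e^{AD}L^D+1\le e^{AD'}$.

Start with $\Pi={\rm id}$ and $D=T$, and apply this for $l=N,\dots,1$. The errors add up to at most $Ne^{-T}$. $\square$
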